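\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Global regularity of graphical flame fronts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the parabolic Bernoulli problem of flame propagation in any dimension. For initial data which are monotone in one direction, and whose front is a uniformly continuous graph, we prove that the high activation energy limit is unique and has a smooth free boundary at all positive times. No smallness or convexity is required. The proof rests on an interior bound for the slope of the front. The same bound gives smooth evolutions of arbitrary locally bounded graphs, and smooth conical flames.
\end{abstract}
\maketitle

\section{Introduction}

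The propagation of a premixed flame is described by the free boundary problem
\begin{equation}\label{fb}
\left\{
\begin{array}{ll}
u_t=\Delta u, & \hbox{in $\{u>0\}$,}\\
|\nabla u|=1, & \hbox{on $F(u):=\partial\{u>0\}$.}
\end{array}\right.
\end{equation}
Here $u=u(x,t)\geq 0$, $x\in\R^n$, $n\geq2$, and $\nabla$ is the gradient in $x$. The free boundary $F(u)$ is the flame front. The problem is the formal limit, as $\eps\to0$, of
\begin{equation}\label{eps}
u^\eps_t=\Delta u^\eps-\beta_\eps(u^\eps),\qquad u^\eps(\cdot,0)=u_0,\qquad \beta_\eps(s)=\frac1\eps\,\beta\Big(\frac s\eps\Big),
\end{equation}
where $\beta$ is Lipschitz, positive on $(0,1)$, zero elsewhere, and $\int\beta=1/2$ (see \cite{BCN}, \cite{CV}). For Lipschitz data, $u^\eps$ denotes the solution with at most linear growth.

Limits of the $u^\eps$ solve \eqref{fb} in various weak senses \cite{CV}, \cite{CLW}, \cite{W}, and their fronts are regular where they are flat \cite{AW}. Smooth solutions exist for a short time \cite{BL}, but they may become singular; see \cite{LMZ} for a recent analysis. Smoothness up to the extinction time has been obtained for classes of radial solutions \cite{GHV} and of concave solutions \cite{DL}.

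The basic configuration of a flame moving through a gas is a different one: $u$ is monotone in one direction, and the front is a graph. In the plane this setting goes back to \cite{M}. In \cite{LVW} it is shown that, under monotonicity assumptions, a classical solution agrees with the limit of \eqref{eps}, provided that the classical solution exists. This leaves the question of whether a graphical front stays smooth, or becomes smooth, when the data are large. For the mean curvature flow the corresponding question was settled by Ecker and Huisken \cite{EH} by means of an interior gradient estimate. For time independent solutions of \eqref{fb}, such an estimate is due to De Silva \cite{D} for $n\leq3$, and to De Silva and Jerison \cite{DJ} for all $n$. To our knowledge, neither the estimate nor the global regularity was known for the evolution problem.

In this paper we prove both, in all dimensions.

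We first fix some notation. Points of $\R^n$ are written $x=(x',x_n)$, and $u_n=\partial u/\partial x_n$. Balls of $\R^{n-1}$ centered at the origin are called $\mathcal B_r$, balls of $\R^n$ are called $B_r(x)$, and
$$C_M:=\mathcal B_1\times(-M,M).$$
A solution of \eqref{fb} is \emph{classical} if it is continuous, $F(u)$ is smooth, and $u$ is smooth up to $F(u)$ from the positive side. A continuous function $u\geq0$ on $\R^n\times[0,\infty)$ is a \emph{smooth graphical solution} if there is $g\in C^\infty(\R^{n-1}\times(0,\infty))$ such that, for $t>0$, $u$ is a classical solution and
$$\{u>0\}=\{x_n>g(x',t)\},\qquad u_n>0\ \ \text{on}\ \ \{x_n\geq g(x',t)\}.$$

We call $u_0\geq0$ \emph{admissible} if it is Lipschitz and nondecreasing in $x_n$, and there is a uniformly continuous function $g_0$ on $\R^{n-1}$ with
$$\{u_0>0\}=\{x_n>g_0(x')\},\qquad \inf_{\{x_n\geq g_0+\sigma\}}u_0>0\quad\text{for all }\sigma>0.$$
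The last condition is automatic if $u_0$ is periodic in $x'$. The function $u_0$ may be bounded, and it may vanish to infinite order on the initial front. Our main result is the following.

\begin{thm}\label{main}
Let $u_0$ be admissible. Then, as $\eps\to0$, the whole family $u^\eps$ converges, uniformly on $\R^n\times[0,T]$ for every $T$, to a smooth graphical solution of \eqref{fb}. The limit does not depend on $\beta$.
\end{thm}

The main tool is a local a priori bound. Let $M,L\geq1$ and $m>0$. Let $u$ be continuous on $\overline{C_M}\times[0,T]$ and a classical solution in $C_M\times(0,T]$, with
\begin{equation}\label{hyp}
\left\{
\begin{array}{ll}
u_n>0,\ \ |\nabla u|\leq L, & \hbox{in $\{u>0\}\cup F(u)$,}\\
u=0, & \hbox{near $\{x_n=-M\}$,}\\
u\geq m, & \hbox{on $\{x_n=M\}$.}
\end{array}\right.
\end{equation}

\begin{thm}\label{grad}
There is $C=C(n,L,m)$ such that
\begin{equation}\label{est}
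u_n\geq\exp\Big(-CM^2\Big(1+\frac1t\Big)\Big)\qquad\text{in}\ \ \{0<u\leq m/2,\ |x'|\leq1/2,\ t>0\}.
\end{equation}
In particular, at time $t$ the slope of $F(u)$ over $\mathcal B_{1/2}$ is at most $\exp(CM^2(1+1/t))$.

Suppose moreover that $\nabla u$ is continuous on $\overline{\{u>0\}}$ up to $t=0$, and that $u_n(\cdot,0)\geq\kappa$ in $\{0<u(\cdot,0)<m\}$, where $0<\kappa\leq 1$. Then the right hand side of \eqref{est} can be replaced by $\kappa\exp(-CM^2)$.
\end{thm}

The proof is an application of the maximum principle to the quotient $e^{|\nabla u|^2/2}/u_n$. As for the quotients of derivatives in \cite{D}, its normal derivative vanishes on $F(u)$. We also take from \cite{D} the use of a cut-off which depends on $u$ and increases into the positive phase. The vertical term in the cut-off plays the same role as in \cite{K} and \cite{D}.

The plan of the paper is the following. Theorem \ref{grad} is proved in Section 2, and in Section 3 we derive a compactness lemma from it. In Section 4 we construct a smooth graphical solution starting from any locally bounded graph, with no condition on its continuity or its growth. We make no claim of uniqueness in that generality. Section 5 contains the proof of Theorem \ref{main}. In the last section we construct smooth conical flames in all dimensions.

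\section{Proof of Theorem \ref{grad}. The gradient bound.}

We begin with two identities.

\begin{lem}\label{ident}
Let $u$ be a classical solution with $u_n>0$, and set
$$Q=\frac12|\nabla u|^2-\log u_n.$$
Then, with $\nu=\nabla u$ the inner unit normal to the front,
\begin{enumerate}
\item $(\Delta-\partial_t)Q=|D^2u|^2+\dfrac{|\nabla u_n|^2}{u_n^2}$ in $\{u>0\}$,
\item $Q_\nu=0$ on $F(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) holds because the derivatives of $u$ are caloric. On the front, the tangential derivatives of $|\nabla u|^2$ vanish, so that $D^2u\,\nu=u_{\nu\nu}\,\nu$. Hence
$$\partial_\nu\Big(\frac12|\nabla u|^2\Big)=u_{\nu\nu},\qquad \partial_\nu u_n=u_{\nu\nu}\,\nu\cdot e_n=u_{\nu\nu}\,u_n,$$
and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{grad}]
Fix a smooth function $\gamma:[0,\infty)\to[-1,1/8]$, depending only on $m$, with
$$\gamma(0)=0,\qquad\gamma'(0)=3,\qquad\gamma\geq0\ \text{ on }[0,m/2],\qquad\gamma=-1\ \text{ on }[m,\infty).$$
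Given $t_0\in(0,T]$, define for $0\leq t\leq t_0$
$$\varphi=\frac t{t_0}-|x'|^2+\frac{x_n}{8M}+\gamma(u)-\frac12.$$
This function has the following properties:
\begin{enumerate}\renewcommand{\theenumi}{\roman{enumi}}
\item $\varphi\leq1$, and $\varphi<0$ if $t=0$, or $|x'|=1$, or $u\geq m$;
\item $\varphi\geq1/8$ if $t=t_0$, $|x'|\leq1/2$ and $u\leq m/2$;
\item $\varphi_\nu\geq3-2-1/8>0$ on $F(u)$;
\item $|(\Delta-\partial_t)\varphi|\leq A(1+1/t_0)$ in $\{u>0\}$, with $A=A(n,L,m)$.
\end{enumerate}
The last one holds since $(\Delta-\partial_t)\varphi=\gamma''(u)|\nabla u|^2-2(n-1)-1/t_0$. Let
$$G=\varphi^Ke^{Q},\qquad K=(1+L^2)\Big(1+257AM^2\Big(1+\frac1{t_0}\Big)\Big).$$
By (i) and \eqref{hyp}, the set $\overline{\{u>0\}}\cap\{\varphi\geq0\}$ is a compact subset of $C_M\times(0,t_0]$. Let $P$ be a point where $G$ attains its maximum over this set. By (ii), the maximum is positive, so $\varphi(P)>0$.

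On $F(u)$ we have $\partial_\nu\log G=K\varphi_\nu/\varphi>0$, by Lemma \ref{ident} and (iii). Therefore $P\in\{u>0\}$. At $P$ the gradient of $\log G$ vanishes, that is
$$K\frac{\nabla\varphi}\varphi=\frac{\nabla u_n}{u_n}-D^2u\,\nabla u.$$
By the Cauchy--Schwarz inequality and Lemma \ref{ident},
\begin{equation}\label{cs}
K^2\frac{|\nabla\varphi|^2}{\varphi^2}\leq(1+L^2)\Big(\frac{|\nabla u_n|^2}{u_n^2}+|D^2u|^2\Big)=(1+L^2)(\Delta-\partial_t)Q\qquad\text{at }P.
\end{equation}
On the other hand,
$$0\geq(\Delta-\partial_t)\log G=K\frac{(\Delta-\partial_t)\varphi}{\varphi}-K\frac{|\nabla\varphi|^2}{\varphi^2}+(\Delta-\partial_t)Q\qquad\text{at }P.$$
We insert \eqref{cs}, multiply by $\varphi^2/K$, and use (i) and (iv). This gives
$$\Big(\frac K{1+L^2}-1\Big)|\nabla\varphi|^2\leq A\Big(1+\frac1{t_0}\Big),$$
hence $|\nabla\varphi(P)|\leq1/(16M)$ by the choice of $K$. Since
$$\varphi_n=\frac1{8M}+\gamma'(u)\,u_n,$$
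we conclude that $1/u_n(P)\leq16M\sup|\gamma'|$. Thus $G\leq G(P)\leq CM$. At the points described in (ii) we obtain
$$\frac1{u_n}\leq e^Q\leq8^K\,CM,$$
which is \eqref{est} at time $t_0$. The slope of the front is at most $|\nabla u|/u_n=1/u_n$.

For the last statement, replace the term $t/t_0$ in $\varphi$ by $1$, and delete $1/t_0$ from (iv) and from $K$. The only new possibility is that $P$ lies on $\{t=0\}$. In that case $u(P)<m$, and so $G(P)\leq e^{L^2/2}/\kappa$.
\end{proof}

\section{A compactness Lemma.}

When $u_n>0$ we describe the level sets of $u$ as graphs, by setting
$$u(x',w(x',z,t),t)=z,\qquad z\geq0,$$
with $w(x',0,t)$ the height of the front. Then $u_n=1/w_z$ and $\nabla'u=-\nabla'w/w_z$, where $\nabla'$ is the gradient in $x'$. Problem \eqref{fb} becomes
\begin{equation}\label{hodo}
\left\{
\begin{array}{ll}
w_t=\Delta'w-2\,\dfrac{\nabla'w\cdot\nabla'w_z}{w_z}+\dfrac{1+|\nabla'w|^2}{w_z^2}\,w_{zz}, & \hbox{for $z>0$,}\\[10pt]
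w_z=\sqrt{1+|\nabla'w|^2}, & \hbox{for $z=0$.}
\end{array}\right.
\end{equation}
The symbol of the operator is $|\xi'-\xi_z\nabla'w/w_z|^2+\xi_z^2/w_z^2$. Thus \eqref{hodo} is a uniformly parabolic quasilinear equation with a uniformly oblique boundary condition, as long as
\begin{equation}\label{unif}
|\nabla'w|+w_z+\frac1{w_z}\leq N.
\end{equation}
We use two standard facts about such problems. The first is the H\"older estimate for the gradient, in the interior and at the boundary, followed by Schauder theory (see \cite[Chapters XII, XIII]{Li} and \cite{NU}). The second is local solvability (see \cite[Section 8.5]{Lu}).

\medskip
\noindent(P1) If a smooth solution of \eqref{hodo} in $\mathcal B_r\times[0,h)\times(t_1,t_2]$ satisfies \eqref{unif}, then each derivative of $w$ is bounded in $\mathcal B_{r-\delta}\times[0,h-\delta]\times[t_1+\delta,t_2]$ by a constant depending only on its order and on $n,N,\delta$. The corresponding interior estimate also holds.

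\medskip
\noindent(P2) Consider the equation for $0<z<Z$, with the boundary condition imposed on both $z=0$ and $z=Z$. Let the initial datum be smooth and periodic in $x'$, with $w_z>0$, and let it satisfy the boundary conditions. Then for a short time there is a periodic solution of class $C^{2+\alpha,1+\alpha/2}$, which is smooth for $t>0$.
\medskip

\begin{lem}\label{comp}
Let $u^j:\R^n\times[0,\infty)\to[0,Z_j]$ be continuous, $L$-Lipschitz in $x$, nondecreasing in $x_n$, and caloric in $\{0<u^j<Z_j,\ t>0\}$, where $Z_j\to\infty$ or $Z_j=\infty$. Fix $m>0$. Assume that for every $y'\in\R^{n-1}$ and $T>0$ there are $y_n$ and $M$ such that, with $y=(y',y_n)$, the functions $u^j(\cdot+y,\cdot)$ are classical solutions satisfying \eqref{hyp} for all large $j$.

Then a subsequence converges locally uniformly to a smooth graphical solution $u$, and
\begin{equation}\label{time}
|u(x,t)-u(x,s)|\leq C(n)\,L\,|t-s|^{1/2}.
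\end{equation}
If $M$ can be chosen independently of $y'$, then for $0<\tau<T$ there is $C$ such that
\begin{equation}\label{one}
\big||\nabla u|-1\big|\leq Cu\qquad\text{in}\ \ \{0<u\leq m/4,\ \tau\leq t\leq T\}.
\end{equation}
\end{lem}

\begin{proof}
We first check \eqref{time} for $u^j$, by the usual argument (compare \cite{CV}). Let $s<t$ and $r=(t-s)^{1/2}$. On any subinterval of $(s,t)$ on which $Lr<u^j(x,\cdot)<Z_j-Lr$, the function $u^j$ is caloric in $B_r(x)$. If $\zeta$ is a standard mollifier on this ball, then
$$\Big|\frac d{dt}\int u^j\zeta\Big|=\Big|\int\nabla u^j\cdot\nabla\zeta\Big|\leq\frac{CL}r,\qquad\Big|\int u^j\zeta-u^j(x,\cdot)\Big|\leq Lr.$$
So $u^j(x,\cdot)$ oscillates by at most $CLr$ on every such subinterval, and \eqref{time} follows by continuity. The $u^j$ are locally bounded by \eqref{hyp}. Hence a subsequence converges locally uniformly to a function $u$, which is nondecreasing in $x_n$ and caloric in $\{u>0,\ t>0\}$.

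By Theorem \ref{grad}, the functions $w^j$ associated with $u^j$ satisfy \eqref{unif} for $|x'-y'|\leq1/2$, $0\leq z\leq m/2$ and $\tau/2\leq t\leq T$. Here $N$ depends only on $n,L,m,M,\tau$. Also $|w^j-y_n|\leq M$ there. By (P1), a further subsequence converges locally smoothly on $\R^{n-1}\times[0,m/4]\times(0,\infty)$ to a solution $w$ of \eqref{hodo} with $w_z>0$. In the limit $u(x',w(x',z,t),t)=z$. Thus $u$ is a classical solution with front $g=w(\cdot,0,\cdot)$, and $u_n>0$ on and near the front. The strong maximum principle gives $u_n>0$ in all of $\{u>0,\ t>0\}$.

Finally, $|\nabla u|=\sqrt{1+|\nabla'w|^2}/w_z$ equals $1$ for $z=0$. If $M$ is independent of $y'$, then by (P1) its derivative in $z$ is bounded uniformly in $x'$. This is \eqref{one}.
\end{proof}

\section{Existence of smooth fronts.}

In this section $u_0\geq0$ is $L$-Lipschitz, $L\geq1$, and nondecreasing in $x_n$. We assume that there are $m>0$ and a function $M_0(R)\geq1$ such that, for all $R>0$,
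\begin{equation}\label{data}
u_0=0\ \ \text{on}\ \ \mathcal B_R\times(-\infty,-M_0(R)],\qquad u_0\geq4m\ \ \text{on}\ \ \mathcal B_R\times[M_0(R),\infty).
\end{equation}
The initial front may contain vertical walls, and it may grow arbitrarily fast.

\begin{thm}\label{exist}
There is a smooth graphical solution $u$ with $u(\cdot,0)=u_0$. It is $2L$-Lipschitz in $x$ and satisfies \eqref{time}. For every $T$ it satisfies \eqref{hyp}, with $2L$ in place of $L$, and with $M$ depending only on $n,L,m,T$ and the function $M_0$.
\end{thm}

\begin{proof}
\emph{Step 1. Approximation of the datum.} Let $\pi_j$ be the $4j$-periodic piecewise linear function with slopes $\pm1$ and $\pi_j(s)=s$ on $[-j,j]$. Set
$$v(x)=u_0(\pi_j(x_1),\dots,\pi_j(x_{n-1}),x_n).$$
Choose $M_j\geq j$ with $v=0$ for $x_n\leq-M_j$ and $v\geq4m$ for $x_n\geq M_j$. With $\zeta$ a mollifier of radius $1/(2jL)$, let
$$\tilde v=v*\zeta-\frac2j+\frac{x_n}{2jM_j}.$$
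This function is smooth and periodic in $x'$, with $\tilde v_n\geq1/(2jM_j)$ and $|\nabla\tilde v|\leq3L/2$. It is negative wherever $v=0$, and
\begin{equation}\label{close}
v-\frac3j\leq\tilde v\leq v-\frac1j\qquad\text{for}\ \ |x_n|\leq M_j.
\end{equation}

Next we correct the gradient on two level sets. Take $\chi\in C_c^\infty(\R)$ with $\chi(0)=0$, $\chi'(0)=1$ and $-\delta\leq\chi'\leq1$. With $a=1/|\nabla\tilde v|$, let
$$\hat v=\tilde v+\eta\,(a-1)\Big(\chi\Big(\frac{\tilde v}\eta\Big)+\chi\Big(\frac{\tilde v-j}\eta\Big)\Big).$$
For small $\eta$ we have $\nabla\hat v=(1+(a-1)\theta)\nabla\tilde v+O(\eta)$, with $-\delta\leq\theta\leq1$. When $\theta\geq0$, the factor $1+(a-1)\theta$ lies between $1$ and $a$. Choosing first $\delta$ and then $\eta$ small, depending on $j$, we obtain
\begin{equation}\label{hat}
|\hat v-\tilde v|\leq\frac1j,\qquad|\nabla\hat v|\leq2L,\qquad\hat v_n\geq\frac{\tilde v_n}{4L}.
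\end{equation}
Moreover $\hat v$ and $\tilde v$ have the same level sets at the heights $0$ and $j$, and $|\nabla\hat v|=1$ on both. Let $u_0^j=\min\{\hat v^+,j\}$. Then $u_0^j\to u_0$ locally uniformly, and $u_0^j=0$ wherever $v=0$.

\medskip
\emph{Step 2. The approximate problems are solvable for all time.} By (P2) with $Z=j$, for a short time there is a periodic function $u^j$, with datum $u_0^j$, which is caloric in $\{0<u^j<j\}$. On the closure of this region $u^j_n>0$, and $|\nabla u^j|=1$ on both of its boundary components. We set $u^j=0$ below the region and $u^j=j$ above it.

Since $|\nabla u^j|^2$ is subcaloric, $|\nabla u^j|\leq2L$. The proof of Lemma \ref{ident} applies on both boundary components, so $Q$ is subcaloric with zero normal derivative. By the maximum principle and Hopf's lemma, $Q$ is bounded above by its initial maximum. Therefore \eqref{unif} holds with a constant $N_j$ independent of time. By (P1), which applies near $z=j$ after the change $(z,w)\to(j-z,-w)$, all derivatives of $w^j$ stay bounded away from $t=0$. Hence (P2) extends $u^j$ to all $t>0$.

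\medskip
\emph{Step 3. Height bounds.} Fix $T$, and let
$$\Lambda=n+2+\frac1m,\qquad R=\Lambda T+3+m+\log(4L),\qquad x^\pm=\pm(M_0(R)+R)\,e_n.$$
For large $j$ we have $u_0^j>2m$ in $B_R(x^+)$ and $u_0^j=0$ in $B_R(x^-)$. The functions $\rho_\pm=(1+|x-x^\pm|^2)^{1/2}$ satisfy $|\nabla\rho_\pm|\leq1$ and $\Delta\rho_\pm\leq n$, and $|\nabla\rho_\pm|\geq3/4$ where $\rho_\pm\geq3$. In what follows $0\leq t\leq T$.

Consider first
$$V=2m\big(1-e^{-(R-\Lambda t-\rho_+)/m}\big).$$
Then $V_t<\Delta V$, $V<2m<j$, and $|\nabla V|>1$ on $\{V=0\}$. At $t=0$ we have $V<u^j$ on the compact set $\{V\geq0\}$. Suppose that equality occurs on this set at a first time. It cannot occur where $V>0$, because $u^j$ is caloric there. It cannot occur where $V=0$, because $u^j$ grows at a rate at most $1$ at its zeros. So the inequality persists. In particular $u^j\geq m$ on $\overline{\mathcal B_1}\times\{x_n^+\}$, and by monotonicity also above this set.

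Consider next
$$V=\frac12\big(4L\,e^{\rho_--R+\Lambda t}-1\big).$$
Then $V_t>\Delta V$, $|\nabla V|\leq1/2$ on $\{V=0\}$, and $|\nabla V|>1$ on $\{V=j\}$. Since $u_0^j\leq2L(|x-x^-|-R)^+$, at $t=0$ we have $u^j<V$ on the closure of $\{u^j>0\}$. As $V\to\infty$ for $|x|\to\infty$, if this inequality fails there is a first point of equality. It cannot lie in $\{0<u^j<j\}$, where $u^j$ is caloric. It cannot lie on the front, where $u^j_\nu=1>V_\nu$. It cannot lie in $\{u^j=j\}$, because there $V$ decreases faster than $u^j$ in the direction $-\nabla V$. Hence $u^j=0$ wherever $V\leq0$. In particular $u^j=0$ on $\overline{\mathcal B_1}\times\{x_n^-\}$, and also below this set.

\medskip
\emph{Step 4. Passage to the limit.} Let $M=M_0(R)+R+1$. In $C_M\times[0,T]$ we have $u^j\leq4LM<j$ for large $j$. So $u^j$ is a classical solution there, and it satisfies \eqref{hyp} with constants $M,2L,m$. Condition \eqref{data} holds for every translate of $u_0$, with another function $M_0$, and Step 3 applies to the corresponding translates of the same sequence $u^j$. Lemma \ref{comp} now gives the solution $u$, and the bounds of Step 3 pass to the limit.
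\end{proof}

\section{Proof of Theorem \ref{main}. The singular limit.}

Let $U\geq0$ be uniformly continuous on $\R^n\times[0,\infty)$, uniformly Lipschitz in $x$, and nondecreasing in $x_n$. We say that $U$ is a \emph{regular subsolution} if the following conditions hold:
\begin{enumerate}
\item for $t>0$, the set $\{U>0\}$ is the region above a smooth graph, $U$ is smooth up to this graph, and $U_t\leq\Delta U$ in $\{U>0\}$;
\item for each $T$ there are $\kappa,h>0$ with $U_n\geq\kappa$ in $\{0<U<h,\ 0<t\leq T\}$;
\item for $0<\tau<T$, we have $|\nabla U|\to1$ as $U\to0^+$, uniformly in $\R^n\times[\tau,T]$.
\end{enumerate}
A \emph{regular supersolution} is defined in the same way, with $U_t\geq\Delta U$. A \emph{regular solution} is both.

We compare these functions with $u^\eps$. The barriers are obtained by composition with one-dimensional profiles, as in \cite{LVW}.

\begin{lem}\label{compare}
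Let $u_0\geq0$ be Lipschitz and let $T>0$. If $U$ is a regular subsolution with $U(\cdot,0)\leq u_0$, then $u^\eps\geq U-o(1)$ uniformly on $\R^n\times[0,T]$ as $\eps\to0$. If $U$ is a regular supersolution with $U(\cdot,0)\geq u_0$, then $u^\eps\leq U+o(1)$ in the same sense.
\end{lem}

\begin{proof}
The upper sign refers to the supersolution, and the lower sign to the subsolution. Take $\kappa,h$ as in (2) for the time $T+1$. Fix a smooth function $\chi$ on $[0,\infty)$ with $\chi(0)=0$, $\chi'(0)=1$ and $\chi=-1$ on $[h/2,\infty)$. Let $C_0=\sup|\chi|$, and fix $A$ with
$$\kappa A\geq C_0+1+2\sup|\chi''|\,\sup|\nabla U|^2.$$
Let $\delta>0$ be so small that $\delta|\chi'|\leq1/2$ and $(C_0+1)\delta\leq h/4$. Then choose $\tau\in(0,1)$ with $|U(x,t+\tau)-U(x,t)|\leq\delta/4$ everywhere. For $0\leq t\leq T$ define
$$V^\pm(x,t)=\theta_\pm\Big(U\big(x\pm A\delta(1+t)e_n,\ t+\tau\big)\Big),\qquad\theta_\pm(s)=s\mp\delta\chi(s).$$
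Notice that $|V^\pm-U|\leq C\delta$, with $C$ independent of $\delta$.

In $\{V^\pm>0\}$ we have
\begin{equation}\label{V1}
\pm(\partial_t-\Delta)V^\pm\geq\delta\Big(\frac A2\,U_n-|\chi''(U)|\,|\nabla U|^2\Big)\geq0,
\end{equation}
since $U_n\geq\kappa$ wherever $\chi''(U)\neq0$. Also $\theta_\pm'(0)=1\mp\delta$. Hence by (3) there is $\eta>0$ such that
\begin{equation}\label{V2}
\pm\Big(1-\frac{|\nabla V^\pm|^2}{1\mp\delta}\Big)\geq0\qquad\text{in}\ \ \{0<V^\pm<\eta\}.
\end{equation}

We claim that
\begin{equation}\label{V3}
V^-(\cdot,0)\leq U(\cdot,0),\qquad V^+(\cdot,0)\geq U(\cdot,0)+\frac\delta2\ \ \text{ where }U(\cdot,0)>0.
\end{equation}
By (2), for $0\leq t\leq1$,
\begin{equation}\label{gain}
0<U(x,t)<\frac{3h}4\quad\Longrightarrow\quad U(x+A\delta e_n,t)\geq U(x,t)+(C_0+1)\delta,
\end{equation}
the case $t=0$ following by continuity. Let $a=U(x-A\delta e_n,\tau)>0$. If $a\geq3h/4$, then $\theta_-(a)=a-\delta$. Otherwise \eqref{gain} applies. In both cases $\theta_-(a)\leq U(x,\tau)-\delta\leq U(x,0)$, which is the first claim. Now let $a=U(x,0)>0$ and $b=U(x+A\delta e_n,\tau)$. If $a\geq3h/4$, then $b\geq a-\delta/4\geq h/2$ and $\theta_+(b)=b+\delta$. Otherwise $b\geq a+(C_0+3/4)\delta$ by \eqref{gain}. In both cases $\theta_+(b)\geq a+\delta/2$, and \eqref{V3} is proved.

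Let $\Psi_\pm$ solve $\Psi_\pm''=\beta(\Psi_\pm)/(1\mp\delta)$ on $[0,\infty)$, with initial conditions
$$\Psi_-(0)=0,\quad\Psi_-'(0)=\sqrt{\frac\delta{1+\delta}},\qquad\qquad\int_0^{\Psi_+(0)}\beta=\frac\delta2,\quad\Psi_+'(0)=0.$$
Both functions are convex and increasing, and they reach the value $1$. Since $\int\beta=1/2$, their slope equals $1$ from then on. Thus there is $S=S(\delta)$ with
$$\Psi_\pm(S)\geq1,\qquad|\Psi_\pm(s)-s|\leq S,\qquad\Psi_-(s)\leq s.$$
Set $v^\pm=\eps\Psi_\pm(V^\pm/\eps)$, where $\eps S<\min\{\eta,\delta/2\}$. In $\{V^\pm>0\}$,
$$(\partial_t-\Delta)v^\pm+\beta_\eps(v^\pm)=\Psi_\pm'\,(\partial_t-\Delta)V^\pm+\beta_\eps(v^\pm)\Big(1-\frac{|\nabla V^\pm|^2}{1\mp\delta}\Big).$$
The last term vanishes unless $V^\pm<\eps S$. So by \eqref{V1} and \eqref{V2} this expression is nonnegative for $v^+$ and nonpositive for $v^-$.

Below the front, $v^+$ is a positive constant and $v^-=0$. Across the front $v^+$ is $C^1$, while the jump of $\nabla v^-$ contributes a nonnegative measure to $\Delta v^-$. Therefore $v^+$ is a weak supersolution and $v^-$ is a weak subsolution of the equation in \eqref{eps}, in all of $\R^n\times(0,T)$. They grow at most linearly, and by \eqref{V3} they are correctly ordered with respect to $u_0$. The comparison principle gives $\pm(v^\pm-u^\eps)\geq0$. Since $|v^\pm-U|\leq C\delta$ and $\delta$ is arbitrary, the lemma follows.
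\end{proof}

We call an admissible datum \emph{nondegenerate} if $\partial_nu_0\geq\kappa$ a.e. in $\{0<u_0<4m\}$ for some $\kappa,m\in(0,1]$.

\begin{lem}\label{nondeg}
If $u_0$ is nondegenerate and $L$-Lipschitz, $L\geq1$, then $u^\eps$ converges, uniformly on $\R^n\times[0,T]$ for every $T$, to a regular solution $u$ which does not depend on $\beta$. This solution has the properties stated in Theorem \ref{exist}, for all translates and with a fixed $m>0$.
\end{lem}

\begin{proof}
After decreasing $m$, we have $u_0\geq4m$ in $\{x_n\geq g_0+1\}$. Since $g_0$ is uniformly continuous, $|g_0(x')-g_0(y')|\leq C(1+|x'-y'|)$. So the translates $u_0(\cdot+y)$ with $y=(y',g_0(y'))$ satisfy \eqref{data} with one and the same function $M_0$. Let $u^j$ and $u$ be as in the proof of Theorem \ref{exist}. The constant $M$ in Step 4 is then independent of $y'$, and \eqref{one} gives condition (3).

We turn to condition (2), using the notation of Step 1. Let $j$ be large and $0\leq\hat v(x)\leq m$. Then $0\leq\tilde v(x)\leq2m$, which forces $|x_n|\leq M_j$. By \eqref{close} we get $1/j\leq v(x)\leq3m$. Hence $0<v<4m$ in the ball of radius $1/(2jL)$ about $x$, and so $\tilde v_n(x)\geq\kappa$. By \eqref{hat},
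$$\partial_nu_0^j\geq\frac\kappa{4L}\qquad\text{in}\ \ \{0<u_0^j<m\}.$$
The last part of Theorem \ref{grad} now bounds $u^j_n$ from below in $\{0<u^j\leq m/2\}$, for $t\leq T$, $|x'-y'|\leq1/2$ and $j$ large. The bound does not depend on $y'$ or $j$, and it passes to the limit.

Thus $u$ is a regular solution, constructed without reference to $\beta$. Both parts of Lemma \ref{compare} apply to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_0$ be admissible and $L$-Lipschitz, $L\geq1$. For $0<\sigma\leq1$ choose a Lipschitz function $g^\sigma$ with $g_0+\sigma/2\leq g^\sigma\leq g_0+\sigma$. Set
$$v_0^\sigma=\min\{u_0,\,Ld\},\qquad d(x)=\operatorname{dist}\big(x,\{x_n\leq g^\sigma\}\big).$$
In $\{d>0\}$ the function $u_0$ has a positive lower bound, and $\partial_nd\geq(1+\operatorname{Lip}(g^\sigma)^2)^{-1/2}$ a.e. Hence $v_0^\sigma$ is nondegenerate and $L$-Lipschitz. Since $u_0(\cdot-\sigma e_n)$ is $L$-Lipschitz and vanishes on $\{d=0\}$,
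\begin{equation}\label{sand}
u_0(\cdot-\sigma e_n)\leq v_0^\sigma\leq u_0.
\end{equation}

Let $v^{\sigma,\eps}$ solve \eqref{eps} with datum $v_0^\sigma$, and let $v^\sigma$ be its limit, given by Lemma \ref{nondeg}. By \eqref{sand} and the comparison principle,
$$v^{\sigma,\eps}(x,t)\leq u^\eps(x,t)\leq v^{\sigma,\eps}(x+\sigma e_n,t).$$
As $v^\sigma$ is $2L$-Lipschitz in $x$, we obtain
$$\limsup_{\eps\to0}\ \sup_{\R^n\times[0,T]}|u^\eps-v^\sigma|\leq2L\sigma.$$
Since $\sigma$ is arbitrary, $u^\eps$ converges uniformly on $\R^n\times[0,T]$ to a function $u$, and $v^\sigma\to u$ as $\sigma\to0$. In particular $u$ does not depend on $\beta$.

It remains to show that $u$ is smooth. By \eqref{sand} we have $v_0^1(\cdot-e_n)\leq v_0^\sigma\leq v_0^1(\cdot+e_n)$, and therefore
$$v^1(x-e_n,t)\leq v^\sigma(x,t)\leq v^1(x+e_n,t).$$
Thus, around any point, the $v^\sigma$ satisfy \eqref{hyp} with constants independent of $\sigma$, and with the value of $m$ which belongs to $v^1$. By Lemma \ref{comp}, their limit $u$ is a smooth graphical solution.
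\end{proof}

\section{Conical flames.}

The flame of a Bunsen burner is modeled by a traveling wave $W(x-cte_n)$, with $W\to1$ in the fresh gas. In the plane, such solutions of the free boundary problem were constructed by Hamel and Monneau \cite{HM}. Here we construct smooth ones in every dimension. The subsolution below is of the type used for reaction-diffusion equations in \cite{NT} and \cite{T}.

Let $c>1$. Let $\nu_i$ be a finite or infinite sequence of unit vectors with $\nu_i\cdot e_n=1/c$, and let $d_i$ be real numbers with $\sum e^{-kd_i}<\infty$ for all $k>0$. Set
$$\ell_i(x)=x\cdot\nu_i+d_i,\qquad\ell=\min_i\ell_i,\qquad\phi=-\frac1k\log\sum_ie^{-k\ell_i}.$$

\begin{thm}\label{cone}
For a suitable $k=k(n,c)>0$, there is a smooth graphical solution of the form $W(x-cte_n)$ with
$$(1-e^{-\phi})^+\leq W\leq(1-e^{-\ell})^+.$$
\end{thm}

For finitely many distinct $\nu_i$, the front is asymptotic to the polyhedron $\{\ell=0\}$ in the regions where a single $\ell_i$ is much smaller than the others. If the $\nu_i$ are dense in a closed set $\Theta$ and $d_i=i$, then the blow-down of the front is the cone $\{\min_{\nu\in\Theta}x\cdot\nu=0\}$. This includes the circular cone.

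\begin{proof}
In this proof $k\leq1$, and the constants depend only on $n$ and $c$. The numbers $p_i=e^{k(\phi-\ell_i)}$ add up to $1$, and
$$\nabla\phi=\sum p_i\nu_i,\qquad\phi_n=\frac1c,\qquad\nabla p_i=kp_i(\nabla\phi-\nu_i).$$
Hence $|\nabla p_i|+|D^2p_i|\leq Ckp_i$. The function
$$\varrho:=1-|\nabla\phi|^2=\frac12\sum_{i,j}p_ip_j|\nu_i-\nu_j|^2$$
is independent of $x_n$, and it satisfies $\Delta\phi=-k\varrho$ and $|\nabla\varrho|+|D^2\varrho|\leq Ck\varrho$. Let $\mu=1/|\nabla\phi|-1$. Since $|\nabla\phi|\geq1/c$,
$$1+\mu\leq c,\qquad\frac\varrho2\leq\mu\leq C\varrho,\qquad|\nabla\mu|+|D^2\mu|\leq Ck\mu.$$

In $\{\phi\geq0\}$ define
$$\psi=\phi+\mu\,\chi(\phi),\qquad\chi(s)=2c\big(1-e^{-s/(2c)}\big),$$
and let $q=1+\mu\chi'(\phi)\in[1,1+\mu]$. Then
$$c\psi_n=q,\qquad|\nabla\psi|^2\leq\frac{q^2}{(1+\mu)^2}+Ck\mu,\qquad\Delta\psi\geq-\frac\mu{2c}-Ck\mu.$$
Since $q-q^2/(1+\mu)^2\geq\mu/(1+\mu)\geq\mu/c$, for small $k$ we obtain
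\begin{equation}\label{sub}
\Delta\psi+c\psi_n-|\nabla\psi|^2\geq\frac\mu{2c}-Ck\mu\geq0.
\end{equation}
On $\{\phi=0\}$ we have $\psi=0$ and $|\nabla\psi|=(1+\mu)|\nabla\phi|=1$. Moreover, with $p=\max p_i$,
$$\ell-\phi=-\frac{\log p}k\geq\frac{1-p}k,\qquad0\leq\psi-\phi\leq C\varrho\leq4C(1-p).$$
So $\phi\leq\psi\leq\ell$ in $\{\phi\geq0\}$, if $k$ is small.

Let $u_0=1-e^{-\psi}$ in $\{\phi\geq0\}$, and $u_0=0$ elsewhere. The first and second derivatives of $\psi$ are bounded, and $\psi_n\geq1/c$. Thus $u_0$ is a nondegenerate datum, and by \eqref{sub} the function $u_0(x-cte_n)$ is a regular subsolution. Each planar wave $(1-e^{t-\ell_i})^+$ is a regular solution which lies above $u_0$ at $t=0$. Let $u$ be the solution given by Lemma \ref{nondeg}. By Lemma \ref{compare},
\begin{equation}\label{trap}
u_0(x)\leq u(x+cte_n,t)\leq(1-e^{-\ell(x)})^+.
\end{equation}

For $s>0$, the function $u(x+cse_n,t+s)$ is a regular solution, and by \eqref{trap} it lies above $u_0$ at $t=0$. By Lemma \ref{compare} it lies above $u$. Hence $u(x+cte_n,t)$ is nondecreasing in $t$, and it converges to a function $W(x)$. By \eqref{trap}, the solutions $u(x+cje_n,t+j)$ satisfy the hypotheses of Lemma \ref{comp} with $m=1/2$. Their limit is $W(x-cte_n)$, which is therefore a smooth graphical solution. The bounds for $W$ follow from \eqref{trap} and $\psi\geq\phi$.
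\end{proof}

\begin{thebibliography}{BCN}

\bibitem[AW]{AW} J. Andersson, G. S. Weiss, \emph{A parabolic free boundary problem with Bernoulli type condition on the free boundary}, J. Reine Angew. Math. 627 (2009), 213--235.

\bibitem[BL]{BL} O. Baconneau, A. Lunardi, \emph{Smooth solutions to a class of free boundary parabolic problems}, Trans. Amer. Math. Soc. 356 (2004), 987--1005.

\bibitem[BCN]{BCN} H. Berestycki, L. A. Caffarelli, L. Nirenberg, \emph{Uniform estimates for regularization of free boundary problems}, in Analysis and Partial Differential Equations, Lecture Notes in Pure and Appl. Math. 122, Dekker, 1990, 567--619.

\bibitem[CLW]{CLW} L. A. Caffarelli, C. Lederman, N. Wolanski, \emph{Pointwise and viscosity solutions for the limit of a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997), 719--740.

\bibitem[CV]{CV} L. A. Caffarelli, J. L. V\'azquez, \emph{A free-boundary problem for the heat equation arising in flame propagation}, Trans. Amer. Math. Soc. 347 (1995), 411--441.

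\bibitem[DL]{DL} P. Daskalopoulos, K.-A. Lee, \emph{Convexity and all-time $C^\infty$-regularity of the interface in flame propagation}, Comm. Partial Differential Equations 27 (2002), 1139--1163.

\bibitem[D]{D} D. De Silva, \emph{Bernstein-type techniques for 2D free boundary graphs}, Math. Z. 260 (2008), 47--60.

\bibitem[DJ]{DJ} D. De Silva, D. Jerison, \emph{A gradient bound for free boundary graphs}, Comm. Pure Appl. Math. 64 (2011), 538--555.

\bibitem[EH]{EH} K. Ecker, G. Huisken, \emph{Interior estimates for hypersurfaces moving by mean curvature}, Invent. Math. 105 (1991), 547--569.

\bibitem[GHV]{GHV} V. A. Galaktionov, J. Hulshof, J. L. V\'azquez, \emph{Extinction and focusing behaviour of spherical and annular flames described by a free boundary problem}, J. Math. Pures Appl. 76 (1997), 563--608.

\bibitem[HM]{HM} F. Hamel, R. Monneau, \emph{Existence and uniqueness for a free boundary problem arising in combustion theory}, Interfaces Free Bound. 4 (2002), 167--210.

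\bibitem[K]{K} N. Korevaar, \emph{An easy proof of the interior gradient bound for solutions to the prescribed mean curvature equation}, Proc. Sympos. Pure Math. 45, Part 2, Amer. Math. Soc., 1986, 81--89.

\bibitem[LVW]{LVW} C. Lederman, J. L. V\'azquez, N. Wolanski, \emph{Uniqueness of solution to a free boundary problem from combustion}, Trans. Amer. Math. Soc. 353 (2001), 655--692.

\bibitem[Li]{Li} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.

\bibitem[LMZ]{LMZ} H. Liu, S. Munoz, Z. Zhao, \emph{Singularity formation and self-shrinkers for the parabolic Bernoulli problem}, arXiv:2608.22574.

\bibitem[Lu]{Lu} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.

\bibitem[M]{M} A. M. Meirmanov, \emph{On a problem with free boundary for parabolic equations}, Mat. Sb. 115 (1981), 532--543.

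\bibitem[NU]{NU} A. I. Nazarov, N. N. Ural'tseva, \emph{The oblique boundary-value problem for a quasilinear parabolic equation}, J. Math. Sci. 77 (1995), 3212--3220.

\bibitem[NT]{NT} H. Ninomiya, M. Taniguchi, \emph{Existence and global stability of traveling curved fronts in the Allen--Cahn equations}, J. Differential Equations 213 (2005), 204--233.

\bibitem[T]{T} M. Taniguchi, \emph{Traveling fronts of pyramidal shapes in the Allen--Cahn equations}, SIAM J. Math. Anal. 39 (2007), 319--344.

\bibitem[W]{W} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003), 311--340.

\end{thebibliography}

\end{document}
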